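\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\les}{\lesssim}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\mm}{\mathbf m}
\newcommand{\bV}{\mathbf V}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Collisions on deep water]{On the inelasticity of collisions of solitary waves on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
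We consider collisions of fully localized solitary waves for the three-dimensional gravity-capillary water wave system in infinite depth. We prove that no solution converges to two solitary waves in one time direction and to a finite sum of solitary waves in the other, with remainders $O(|t|^{-2-\delta})$ for some $\delta>0$. The waves may have any amplitudes and any distinct subcritical velocities. No symmetry, stability or nondegeneracy is assumed. The same conclusion holds for the overtaking collision of any number of waves. The obstruction is the emission of long gravity waves caused by the dipole interaction of the solitary waves.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

We study the three-dimensional gravity-capillary water wave system for a fluid of infinite depth,
\begin{equation}\label{ww}
\begin{cases}
\Delta_X\phi=0 &\text{in } \Omega_t=\{X=(x,y)\in\R^2\times\R:\ y<\eta(t,x)\},\\
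\eta_t=\bn\cdot u &\text{on } y=\eta,\\
\phi_t+\frac12|u|^2+g\eta=\sigma\kappa &\text{on } y=\eta,
\end{cases}
\end{equation}
where $u=\nabla_X\phi$ is the velocity, $\bn=(-\nabla\eta,1)$, $\kappa=\dv(\nabla\eta/|\bn|)$, and $g,\sigma>0$ are the coefficients of gravity and surface tension.

In integrable models of water waves, such as the KdV and KP-I equations, solitary waves collide without leaving any radiation behind. It is a classical question whether such elastic collisions can occur for the full equations. The following is known about this question and its analogues.

$\bullet$ \emph{Generalized KdV equations}. For the quartic nonlinearity, Martel and Merle proved inelasticity for very different speeds \cite{MM1}, for nearly equal speeds \cite{MM2}, and in an explicit range of speeds \cite{MM3}. Liu and Yang \cite{LY} recently treated all pairs of speeds. For other nonlinearities, see \cite{Mu}.

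$\bullet$ \emph{The energy critical wave equation in dimension five}. Here the solitons decay algebraically. Martel and Merle \cite{MM4} showed that the interaction of their tails produces radiation, with no restriction on the speeds. In \cite{MM5} they classify the multi-solitons with collinear velocities, assuming an algebraic rate of convergence.

$\bullet$ \emph{Water waves of finite depth}. The residual of a collision was studied numerically and experimentally in \cite{CGHHS}. Solutions which converge to a sum of solitary waves in one time direction were constructed, in the presence of surface tension, by Ming, Rousset and Tzvetkov \cite{MRT}.

$\bullet$ \emph{Water waves of infinite depth}. Fully localized solitary waves of \eqref{ww} were constructed by Buffoni, Groves and Wahl\'en \cite{BGW}; for nonexistence when $\sigma=0$, see \cite{LN}. Wheeler \cite{Wh} proved, under a decay assumption, that their far field is a nonzero dipole. Inelastic head-on and overtaking collisions were computed by Wang and Milewski \cite{WM} for a cubic truncation of \eqref{ww}. See \cite{MVW} for computations in two dimensions and \cite{MD} for experiments.

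As far as we know, inelasticity has not been proved for \eqref{ww} for any pair of solitary waves. Our goal is to prove it for all pairs at once, within a class of solutions defined by a rate of convergence.

Let $\psi(t,x)=\phi(t,x,\eta(t,x))$. A solution is determined by $U=(\eta,\psi)$, and it preserves the energy and the momentum
\begin{equation*}
E=\frac12\int_{\Omega_t}|u|^2\,dX+\int_{\R^2}\Big(\frac g2\eta^2+\sigma(|\bn|-1)\Big)dx,\qquad P=\int_{\R^2}\eta\nabla\psi\,dx.
\end{equation*}
Accordingly, for $s\geq0$ we use the spaces
\begin{equation*}
Z^s=H^{s+1}(\R^2)\times\big(\dot H^{\frac12}(\R^2)\cap\dot H^{s+\frac12}(\R^2)\big),
\end{equation*}
where $\dot H^{\frac12}(\R^2)$ is realized as a subspace of $L^4(\R^2)$. Thus $Z^0$ is the energy space.

By a \emph{solitary wave} of velocity $c\in\R^2$ we mean a nonzero $Q\in\bigcap_sZ^s$ such that $Q(x-ct)$ solves \eqref{ww} and $|c|<c_*$. Here $c_*=(4g\sigma)^{1/4}$ is the least phase speed of linear waves. The waves of \cite{BGW}, which are smooth by elliptic regularity, are examples for all speeds slightly below $c_*$.

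We call a solution $U\in C(\R;Z^3)$ a \emph{pure multi-soliton of type $(N_-,N_+)$} if the following holds for each sign. There are solitary waves $Q_j^\pm$, $1\le j\le N_\pm$, with pairwise distinct velocities $c_j^\pm$, continuous curves $x_j^\pm(t)$ in $\R^2$, and $\delta>0$ such that, as $t\to\pm\infty$,
\begin{equation}\label{pure}
\frac{x_j^\pm(t)}{t}\to c_j^\pm,\qquad
\Big\|U(t)-\sum_{j=1}^{N_\pm}Q_j^\pm(\cdot-x_j^\pm(t))\Big\|_{Z^3}=O(|t|^{-2-\delta}).
\end{equation}
The incoming and outgoing waves need not be related. We write $P_j^\pm$ for the momentum of $Q_j^\pm$.

\begin{theorem}\label{main}
Let $U$ be a pure multi-soliton of \eqref{ww} of type $(N_-,N_+)$.
\begin{itemize}
\item[(i)] One has $N_-\neq2$ and $N_+\neq2$.
\item[(ii)] If, for one of the two signs, the velocities $c_j^\pm$ lie on a line through the origin, then for that sign
\begin{equation*}
\sum_{j<k}\frac{P_j^\pm\cdot P_k^\pm}{|c_j^\pm-c_k^\pm|^3}=0.
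\end{equation*}
In particular, if these velocities all point in the same direction, then $N_\pm\leq1$.
\end{itemize}
\end{theorem}

\begin{remark}
(a) Part (i) covers head-on, overtaking and oblique collisions, of any amplitudes. It also excludes the fusion of two waves into one, and the splitting of one wave into two, without radiation.

(b) The rate in \eqref{pure} is a hypothesis which we have not been able to remove. It is weaker than the size $|t|^{-3}$ of the velocity that each wave induces near the others, and the curves $x_j^\pm$ are free to absorb the resulting deflection. We do not exclude slower convergence, and we give no lower bound for the radiated energy. Nor do we construct solutions satisfying \eqref{pure} in one time direction.

(c) The condition $|c|<c_*$ is only used to prove the decay and the zero mass of solitary waves in Lemma \ref{solitary}. Hence the theorem also applies to smooth waves of any speed which satisfy the decay assumptions of \cite{Wh}.
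\end{remark}

By interpolation between $Z^0$ and $Z^s$ with $s$ large, Theorem \ref{main} has the following form in the energy space.

\begin{corollary}
Let $U$ be a global solution of \eqref{ww} which is bounded in every $Z^s$. Suppose that \eqref{pure} holds as $t\to-\infty$ with $N_-=2$ and with $Z^0$ in place of $Z^3$. Then, for any finite family of solitary waves $Q_j$ with distinct velocities $c_j$, any continuous curves with $x_j(t)/t\to c_j$, and any $\delta>0$,
\begin{equation*}
\limsup_{t\to+\infty}\,t^{2+\delta}\Big\|U(t)-\sum_jQ_j(\cdot-x_j(t))\Big\|_{Z^0}=\infty.
\end{equation*}
\end{corollary}

The proof does not follow the solution through the collision. As in \cite{MM4}, the obstruction is found at large times. We test \eqref{ww} against linear waves of period $T\gg1$, whose wavelength $T^2$ is much larger than the distance between the solitary waves at time $T$. For a pure multi-soliton, this shows that three moments of a quadratic stress tensor behave, on average, like polynomials in time. On the other hand, the waves exchange momentum through a dipole force of size $t^{-4}$. Virial identities express the three moments in terms of the positions and momenta of the waves. The resulting linear system for the deflections of the positions has no solution. The linearized operator around a solitary wave is never used.

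Several ingredients are known. Treating a quadratic stress as a multipole source goes back to Lighthill \cite{Li}. Expanding a quadratic source at zero frequency to obtain rigidity is a technique from unique continuation for nonlocal equations, see \cite{FLP,CRP}. Harmonic test functions for water waves appear in \cite{AFM,Ol}, and our momentum and virial identities are variants of those in \cite{BO,AIT,AZ}. The formula for the force on a dipole is Lagally's \cite{La}.

The plan of the paper is the following. Section \ref{prelim} contains the notation, some integral identities and the far field of solitary waves. In Section \ref{local} we localize the energy and derive the constraints on the moments. Theorem \ref{main} is proved in Section \ref{collisions}. The appendix contains the proof of Lemma \ref{solitary}.

\section{Notation and Preliminaries}\label{prelim}

We write $a\les b$ when $a\le Cb$, where $C$ may depend on the solution under consideration. We set $\jb{z}=(1+|z|^2)^{1/2}$, $\|\cdot\|=\|\cdot\|_{L^2}$ and $A:B=\sum A_{ik}B_{ik}$. The symbols $\nabla$, $\dv$, $\Delta$ refer to the horizontal variable $x=(x^1,x^2)$, and $\nabla_X$ is the full gradient. A vector $c\in\R^2$ is identified with $(c,0)$, and $\be=(0,0,1)$. In an integral with respect to $dx$ alone, functions of $X$ are evaluated at $y=\eta$ unless indicated otherwise. In every dimension, $\chi$ is a smooth radial function with values in $[0,1]$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

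For $f$ defined in $\Omega_t$ we put $\tilde f(x,y)=f(x,y+\eta(x))$ on $\R^3_-=\{y<0\}$. This change of variables preserves volume. We use the standard elliptic theory for \eqref{ww}, see \cite{ABZ,Lan}. If $U$ stays bounded in $Z^3$, then $\eta$ is bounded in $C^2$, $u$ is $C^1$ up to the boundary, and $\tilde u$ is bounded in $H^2(\R^3_-)$. Moreover, $\phi$ and $\phi_t$ are the harmonic extensions of their traces in $\dot H^1(\Omega_t)\subset L^6(\Omega_t)$.

Let $a$ be compactly supported in $\R^2$ and smooth away from $0$, with $|\partial^\gamma a(\xi)|\les|\xi|^{p-|\gamma|}$ for some $p>0$ and all $\gamma$. A dyadic decomposition gives, for each fixed $L$,
\begin{equation}\label{kernel}
\Big|\int e^{ix\cdot\xi+|\xi|y}a(\xi)\,d\xi\Big|\les\jb{X}^{-2-p},\qquad y\le L.
\end{equation}

\subsection{Integral identities}

Let $\mm=\eta\nabla\psi$ and
\begin{equation*}
\mathcal C=|\bn|^{-1}\bn\otimes\bn+\be\otimes\be-\bn\otimes\be-\be\otimes\bn.
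\end{equation*}
We define the energy measure $e=e(t)$ and the stress measure $\T=\T(t)$ by
\begin{equation*}
\begin{aligned}
\int f\,de&=\frac12\int_{\Omega_t}f|u|^2\,dX+\int f\Big(\frac g2\eta^2+\sigma(|\bn|-1)\Big)dx,\\
\int A:d\T&=\int_{\Omega_t}A:(u\otimes u)\,dX+\sigma\int A:\mathcal C\,dx.
\end{aligned}
\end{equation*}
The measure $\T$ is symmetric. Since $|\mathcal C|\les|\nabla\eta|^2$, we have $|\T|\les e$. We also set $\mathcal E(t,r)=e(t)(\{|X|>r\})$.

\begin{lemma}\label{identities}
Let $U\in C(\R;Z^3)$ solve \eqref{ww}.
\begin{itemize}
\item[(i)] Let $V(t,x)$ be a smooth horizontal vector field, compactly supported in $x$. Let $\beta(t,y)$ be smooth, compactly supported in $y$, and equal to $y$ near the range of $\eta(t)$. With $\bV=(\beta_yV,-\beta\dv V)$,
\begin{equation}\label{momentum}
\frac d{dt}\int V\cdot\mm\,dx=\int V_t\cdot\mm\,dx+\int\nabla_X\bV:d\T+\frac12\int\eta^2(g-\sigma\Delta)\dv V\,dx.
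\end{equation}
\item[(ii)] Let $h(t,X)$ be smooth and harmonic in $X\in\R^3$. Assume that $h$ and its derivatives are $O(\jb{X}^{-4})$ in each half-space $\{y\le L\}$, locally uniformly in $t$. Set $\mathcal A_h=\int_{\Omega_t}u\cdot\nabla_Xh\,dX-\int\!\int_0^\eta h_t\,dy\,dx$. Then
\begin{equation}\label{harmonic}
\frac d{dt}\mathcal A_h=\int\nabla_X^2h:d\T-\int\!\!\int_0^\eta(h_{tt}+gh_y+\sigma h_{yyy})\,dy\,dx.
\end{equation}
\item[(iii)] Let $w(X)$ be smooth, constant for large $|X|$, and independent of $y$ near the surface. Then
\begin{equation}\label{energy}
\frac d{dt}\int w\,de=-\int_{\Omega_t}\phi_t\,u\cdot\nabla_Xw\,dX-\sigma\int\eta_t\frac{\nabla\eta}{|\bn|}\cdot\nabla w\,dx.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We have $u_t+u\cdot\nabla_Xu=\nabla_X(\phi_t+\frac12|u|^2)$. For a divergence-free field $\bV$, the transport theorem and the formula for the first variation of area therefore give
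\begin{equation}\label{weak}
\begin{aligned}
\frac d{dt}\int_{\Omega_t}u\cdot\bV\,dX={}&\int_{\Omega_t}\big(u\cdot\bV_t+\nabla_X\bV:u\otimes u\big)dX\\
&-g\int\eta\,\bV\cdot\bn\,dx+\sigma\int\nabla_X\bV:\frac{\bn\otimes\bn}{|\bn|}\,dx.
\end{aligned}
\end{equation}

In case (i), $\bV\cdot\bn=-\dv(\eta V)$ on the surface. Hence $\int_{\Omega_t}u\cdot\bV=\int V\cdot\mm$, and the same holds for $\bV_t$. Also, on the surface,
\begin{equation*}
\nabla_X\bV:\big(|\bn|^{-1}\bn\otimes\bn-\mathcal C\big)=\eta\nabla\eta\cdot\nabla\dv V-\dv V.
\end{equation*}
Integration by parts yields \eqref{momentum}.

In case (ii), the integrals of $h$ and of its derivatives over horizontal planes are affine in $y$ and tend to zero as $y\to-\infty$, so they vanish. Take $\bV=\nabla_Xh$ in \eqref{weak} and use
\begin{equation*}
\int_{\Omega_t}u\cdot\nabla_Xh_t=\int h_t\eta_t\,dx,\qquad
\int\eta\,\bn\cdot\nabla_Xh\,dx=\int_{\Omega_t}h_y=\int\!\!\int_0^\eta h_y\,dy\,dx.
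\end{equation*}
Since $\int\bn\cdot\nabla_Xh_y\,dx=0$, we also have
\begin{equation*}
\int\nabla_X^2h:\big(|\bn|^{-1}\bn\otimes\bn-\mathcal C\big)dx=-\int h_{yy}\,dx=-\int\!\!\int_0^\eta h_{yyy}\,dy\,dx.
\end{equation*}
This proves \eqref{harmonic}. For (iii), we differentiate and integrate by parts in the terms $w\,u\cdot\nabla_X\phi_t$ and $w|\bn|^{-1}\nabla\eta\cdot\nabla\eta_t$. The surface terms containing $w\eta_t$ cancel by the last equation in \eqref{ww}.
\end{proof}

\subsection{Harmonic extensions and solitary waves}

\begin{lemma}\label{poisson}
Let $\|\eta\|_{C^2}\le L$ with $L\geq1$. Let $F$ be the decaying harmonic extension of $f\in H^1(\R^2)$ to $\Omega=\{y<\eta\}$. For $r\geq10L$,
\begin{equation*}
\|F\|_{L^2(\Omega\cap\{r\le|X|\le3r\})}\le C_L\big(r^{\frac12}\|f\|_{L^2(|x|>r/2)}+r^{-\frac12}\|f\|_{L^1(|x|<r/2)}\big).
\end{equation*}
\end{lemma}

\begin{proof}
Put $\rho(X)=\eta(x)-y$. Suppose that $H$ is harmonic in $\Omega\cap B(X_0,\ell)$ with $X_0\in\partial\Omega$, vanishes on $\partial\Omega$, and satisfies $|H|\le1$. Then $|H|\les\rho/\ell$ in $\Omega\cap B(X_0,\ell/2)$. For $\ell\les1$ this is the boundary Lipschitz estimate. For large $\ell$, the extension of $|H|$ by zero is subharmonic and vanishes for $y\geq L$. Thus $|H|\les(1+\rho)/\ell$, and we conclude by the estimate at unit scale.

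Applying this in each variable to the Green function, which is at most $|X-X'|^{-1}$, we bound it by $C\rho(X)\rho(X')|X-X'|^{-3}$. Consequently
\begin{equation*}
|F(X)|\les\int\frac{\rho(X)\,|f(x')|}{(\rho(X)+|x-x'|)^3}\,dx'.
\end{equation*}
For the part $|x'|>r/2$ we use Young's inequality on each level set of $\rho$. For $|x'|<r/2$ and $|X|\geq r$, the kernel is $O(r^{-2})$.
\end{proof}

The next lemma is proved in the appendix. Under an a priori decay assumption, the dipole asymptotics and the zero mass are due to Wheeler \cite{Wh}.

\begin{lemma}\label{solitary}
Let $Q=(\eta,\psi)$ be a solitary wave with velocity $c$ and momentum $P$.
\begin{itemize}
\item[(i)] One has $|\eta|+|\nabla\eta|+|\nabla^2\eta|+|\nabla\psi|\les\jb{x}^{-3}$, $|u|\les\jb{X}^{-3}$ and $|\phi|\les\jb{X}^{-2}$.
\item[(ii)] One has $\int\eta\,dx=0$ and $c\neq0$, and $P$ is a positive multiple of $c$.
\item[(iii)] As $\lambda\to\infty$, $\lambda^3u(\lambda X)\to\frac1{2\pi}\nabla_X(P\cdot\nabla)|X|^{-1}$ locally uniformly in $\R^3_-$.
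\end{itemize}
\end{lemma}

\section{Localization of the energy and long waves}\label{local}

In this section and the next, $U$ is a pure multi-soliton. We may assume $\delta<\frac16$, and we set $\vt(t)=\jb{t}^{-2-\delta}$. We use the outgoing waves for $t\geq0$ and the incoming waves for $t<0$, and drop the signs. Let $\eta_j,\psi_j,\phi_j,u_j,\T_j$ be the quantities associated with $Q_j(\cdot-x_j(t))$. The functions $\tilde\phi_j$ and $\tilde u_j$ are defined using $\eta_j$. We put
\begin{equation*}
\ve_\eta=\eta-\sum_j\eta_j,\quad \ve_\psi=\psi-\sum_j\psi_j,\quad v=\tilde u-\sum_j\tilde u_j,\quad\varrho=\eta_t+\sum_jc_j\cdot\nabla\eta_j.
\end{equation*}
Thus $\|(\ve_\eta,\ve_\psi)\|_{Z^3}\les\vt$ and $\|v\|_{H^2}\les1$ for all $t\in\R$.

\begin{lemma}\label{approx}
For all $t\in\R$,
\begin{equation}\label{error}
\|v\|+\|\varrho\|_{\dot H^{-1/2}}+\Big\|\tilde\phi-\sum_j\tilde\phi_j\Big\|_{L^6}\les\vt(t).
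\end{equation}
Moreover, the outgoing curves in \eqref{pure} can be chosen of class $C^1$, with
\begin{equation}\label{centers}
x_j(t)=c_jt+a_j+\xi_j(t),\qquad|\xi_j(t)|\les\jb{t}^{-1-\delta},\qquad|\dot\xi_j(t)|\les\vt(t),
\end{equation}
for some constants $a_j\in\R^2$.
\end{lemma}

\begin{proof}
Let $\nabla^\eta=(\nabla-\nabla\eta\,\partial_y,\partial_y)$. Then $\tilde u=\nabla^\eta\tilde\phi$, and
\begin{equation*}
\int_{\R^3_-}\tilde u\cdot\nabla^\eta\Theta\,dX=\int\eta_t\,\Theta(x,0)\,dx,\qquad\Theta\in\dot H^1(\R^3_-).
\end{equation*}
Each solitary wave satisfies the same relations with $\eta_j$ and $-c_j\cdot\nabla\eta_j$ in place of $\eta$ and $\eta_t$. By Lemma \ref{solitary} (i) and the separation of the curves,
\begin{equation*}
\big\||\nabla(\eta-\eta_j)|\,\tilde u_j\big\|\les\|\nabla\ve_\eta\|_{L^\infty}+\sum_{k\neq j}\big\|\jb{x-x_k}^{-3}\jb{x-x_j}^{-\frac52}\big\|_{L^2_x}\les\vt.
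\end{equation*}
Hence $\Psi=\tilde\phi-\sum\tilde\phi_j$ satisfies $\|v-\nabla^\eta\Psi\|\les\vt$, and
\begin{equation*}
\int v\cdot\nabla^\eta\Theta\,dX=\int\varrho\,\Theta(x,0)\,dx+O(\vt\|\nabla_X\Theta\|).
\end{equation*}
The choice $\Theta=\Psi-e^{y|D|}\ve_\psi$, which has zero trace, gives $\|\nabla_X\Psi\|+\|v\|\les\vt$. Taking for $\Theta$ an arbitrary harmonic extension then gives the bound on $\varrho$. This proves \eqref{error}.

Now let $\eta_j^0$ be the elevation of $Q_j$ and $\Phi(z)=\int\eta_j^0(x-z)\nabla\eta_j^0(x)\,dx$. Then $\Phi(0)=0$, and $D\Phi(0)=-\int\nabla\eta_j^0\otimes\nabla\eta_j^0$ is invertible. For large $t$ and $0\le s\le1$, set
\begin{equation*}
f(s)=\int\eta(t+s,x)\nabla\eta_j^0(x-x_j(t)-c_js)\,dx,\qquad z(s)=x_j(t+s)-x_j(t)-c_js.
\end{equation*}
We have $f(s)=\Phi(z(s))+O(\vt(t))$. Since
\begin{equation*}
\eta_t+c_j\cdot\nabla\eta=\varrho+c_j\cdot\nabla\ve_\eta+\sum_{k\neq j}(c_j-c_k)\cdot\nabla\eta_k,
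\end{equation*}
we also have $f'(s)=O(\vt(t))$. As $z$ is continuous and $z(0)=0$, it follows that $|z(s)|\les\vt(t)$. We replace $x_j(t)$ by $\int_0^1(x_j(t+s)-c_js)\,ds$. This changes $x_j$ by $O(\vt)$, so \eqref{pure} and \eqref{error} remain valid. The derivative of the new curve is $c_j+z(1)$, and \eqref{centers} follows.
\end{proof}

Fix $L\geq1$ bounding the $C^2$ norms of $\eta$ and of all $\eta_j$. Fix $C_0$ so that $L$, $|x_j(t)|$ and $|c_j^+t+a_j|$ are at most $C_0\jb{t}/10$ for all $t\in\R$. Although \eqref{pure} contains no spatial weight, it forces the following decay.

\begin{proposition}\label{decay}
After decreasing $\delta$, one has, for $t\in\R$ and $r\geq C_0\jb{t}$,
\begin{equation}\label{exterior}
\mathcal E(t,r)\les r^{-3}+\vt(t)^2\,\omega(t,r)^{\frac53},\qquad\omega(t,r):=\min\{1,\jb{t}^2/r\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $w_r=(1-\chi(x/r)\chi(y/r))^2$ and
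\begin{equation*}
m_r(t)=\Big(\int w_r\,de\Big)^{\frac12},\qquad d(t,r)=\|\ve_\eta\|_{H^1(|x|>r)}+\|v\|_{L^2(|X|>r)}.
\end{equation*}
For $r\geq C_0\jb{t}$, Lemma \ref{solitary} (i) gives
\begin{equation}\label{compare}
d(t,4r)\les m_r(t)+r^{-\frac32},\qquad m_r(t)\le\mathcal E(t,r)^{\frac12}\les d(t,r/2)+r^{-\frac32}.
\end{equation}
So it suffices to prove
\begin{equation}\label{induct}
d(t,r)\les\vt(t)\,\omega(t,r)^a,\qquad t\in\R,\ r>0,
\end{equation}
with $a=\frac56$. By \eqref{error}, this holds with $a=0$. We show that if it holds for some $a\in[0,\frac12]$, then it holds for $\frac12+b$, where $b=\frac{2a}3$, with a smaller $\delta$. Two applications finish the proof. We only need to consider large $r$ and $|t|\le r^{1/2}$, since otherwise $\omega\sim1$.

The trace of $\phi_t$ is $f=-g\eta+\sigma\kappa-\frac12|u|^2$. Writing $v_0=v(\cdot,0)$ and $f_*=|\ve_\eta|+|\nabla^2\ve_\eta|+|v_0|^2$, we have
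\begin{equation*}
|f|\les\sum_j\jb{x-x_j}^{-3}+f_*,\qquad|\eta_t|\les\sum_j\jb{x-x_j}^{-3}+|v_0|.
\end{equation*}
We use the interpolation and trace inequalities on $\{|x|>r'\}$, which are uniform for $r'\geq1$ and also hold on the whole space. They give
\begin{gather*}
\|\nabla^2\ve_\eta\|_{L^2(|x|>r')}\les d(t,r')^{\frac23}\|\ve_\eta\|_{H^4}^{\frac13},\\
\|v_0\|_{L^4(|x|>r')}^2\les d(t,r')\|v\|_{H^2},\qquad\|v_0\|_{L^2(|x|>r')}\les d(t,r')^{\frac34}\|v\|_{H^2}^{\frac14}.
\end{gather*}
Thus $\|f_*\|_{L^2(|x|>r')}\les\vt\,\omega(t,r')^b$ for all $r'>0$. Summing over dyadic annuli, we get $\|f_*\|_{L^1(|x|<r)}\les r\vt\,\omega(t,r)^b$. Since $\vt^{-1/4}\les r^{1/2}$, we also get $\|v_0\|_{L^2(|x|>r)}\les r^{1/2}\vt\,\omega(t,r)^b$. Now \eqref{energy}, the bound $|\nabla_Xw_r|\les r^{-1}w_r^{1/2}$ and Lemma \ref{poisson} yield
\begin{equation}\label{flux}
\Big|\frac d{dt}m_r^2\Big|\les m_r\big(r^{-\frac32}+r^{-\frac12-b}\jb{t}^{2b-2-\delta}\big),\qquad|t|\le r^{\frac12}.
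\end{equation}

Let $t_r=r^{3/(6+2\delta)}$ and $\delta'=\delta/(6+2\delta)$, so that $t_r<r^{1/2}$ and
\begin{equation*}
t_r^{-2-\delta}=t_r\,r^{-\frac32}=r^{-1-\delta'}.
\end{equation*}
For $t_r\le|t|\le r^{1/2}$, \eqref{compare} and \eqref{error} give $m_r(t)\les r^{-1-\delta'}$. For $|t|\le t_r$ we integrate \eqref{flux} from the nearer of the times $\pm t_r$, and use $2b\le\frac23$. In both cases,
\begin{equation*}
m_r(t)\les r^{-1-\delta'}+r^{-\frac12-b}\jb{t}^{2b-1-\delta}\les\jb{t}^{-2-2\delta'}\omega(t,r)^{\frac12+b}.
\end{equation*}
By \eqref{compare}, this is \eqref{induct} with $\frac12+b$ and $2\delta'$ in place of $a$ and $\delta$.
\end{proof}

Let $\zeta=x^1+ix^2$. Consider the harmonic polynomials and the moments
\begin{equation*}
H_0=\tfrac12|x|^2-y^2,\quad H_1=\tfrac12\zeta^2,\quad H_2=\tfrac13\zeta^3,\qquad S_\ell(t)=\int\nabla_X^2H_\ell:d\T(t).
\end{equation*}
These integrals converge by \eqref{exterior}. The next result expresses that a pure multi-soliton neither emits nor absorbs long waves.

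\begin{proposition}\label{longwaves}
Let $q\in C_0^\infty((1,2))$ satisfy $\int s^iq(s)\,ds=0$ for $0\le i\le20$. Let $n\in\{2,3\}$ be the degree of $H_\ell$. Then
\begin{equation*}
\int q(t/T)S_\ell(t)\,dt=o(T^{n-4})\qquad\text{as }T\to\infty.
\end{equation*}
\end{proposition}

\begin{proof}
\underline{\bf The test function}. Let $\nu=0,2,3$ for $\ell=0,1,2$, respectively. Let $F$ be a multiple of
\begin{equation*}
\int_0^{2\pi}e^{y+i(x^1\cos\theta+x^2\sin\theta)}e^{i\nu\theta}\,d\theta=2\pi i^\nu e^yJ_\nu(|x|)e^{i\nu\arg\zeta}.
\end{equation*}
By the power series of the Bessel function, the multiple can be chosen so that $\nabla_X^2F=\nabla_X^2H_\ell+O(|X|^{n-1})$ near $0$. All derivatives of $F$ are bounded in $\{y\le1\}$.

Let $b(\tau)$ be the smooth positive solution of $gb+\sigma\tau^4b^3=1$, and put $k=k(\lambda)=\lambda^2b(\lambda/T)$. With $s=t/T$ and $Y=X/T^2$, define
\begin{equation*}
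h(t,X)=\frac{T^4}{2\pi}\int e^{i\lambda s}k^{-n}F(kY)\,\widehat q(\lambda)\,\chi(T^{-\frac12}\lambda)\,d\lambda.
\end{equation*}
Since $\widehat q$ vanishes to order $21$ at zero, the amplitudes $k^{-n}\widehat q\,\chi(T^{-1/2}\cdot)$ form a bounded set of Schwartz functions. The function $h$ is harmonic, and $h_{tt}+gh_y+\sigma h_{yyy}=0$. We claim that, for $y\le L$, large $T$ and any fixed $M$,
\begin{align}
|\nabla_X^2h|&\les T^{-M}\jb{t}^{-2}+\min\{1,|Y|\}^M&&\text{if }t\notin[T,2T],\label{h1}\\
|\nabla_X^2h|&\les(T/|t|)^M&&\text{if }|t|\geq T,\ |X|\le C_0\jb{t}.\label{h2}
\end{align}
Moreover, for $t\in[T,2T]$, the remainder $\mathcal R=\nabla_X^2h-T^{4-2n}q(s)\nabla_X^2H_\ell(X)$ satisfies
\begin{equation}\label{h3}
|\mathcal R|\les T^{-M}+\min\{|Y|,|Y|^{n-1}\},\qquad|\nabla_X\mathcal R|\les T^{-M}+T^{-2}|Y|^{n-2}.
\end{equation}

Indeed, $\nabla_X^2h$ and all its derivatives in $Y$ are bounded uniformly in $T$. Its Taylor term of degree $i$ at $Y=0$ vanishes for $i<n-2$. For $i\geq n-2$ it is the corresponding term of $\nabla_X^2F$ multiplied by $q_i(s)$, where
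\begin{equation*}
\widehat{q_i}=k^{i+2-n}\,\widehat q\,\chi(T^{-\frac12}\cdot).
\end{equation*}
Expanding $b$ at zero, we see that $q_i$ is a linear combination of derivatives of $q$, up to $O(T^{-M}\jb{s}^{-2})$ for any $M$. For $i=n-2$ this combination is $q$. Taylor's formula now gives \eqref{h1} and \eqref{h3}.

For \eqref{h2}, we insert the definition of $F$ and integrate by parts in $\lambda$. The exponent is $i\lambda s+k(\lambda)z$ with $z\in\mathbb C$ and $|z|\les|Y|\les|s|/T$. Its real part is bounded above. For $|\lambda|\le2T^{1/2}$, its first derivative has modulus at least $|s|/2$, and its higher derivatives are $O(|s|)$. This proves \eqref{h2}. For fixed $T$, the same argument applies to $\nabla_Xh$ and $h_t$.

\underline{\bf An exact identity}. Fix a large $T$. Passing from $(\lambda,\theta)$ to $\xi=T^{-2}k(\cos\theta,\sin\theta)$, we write
\begin{equation*}
h=\sum_\pm\int e^{\pm it\sqrt{g|\xi|+\sigma|\xi|^3}}e^{ix\cdot\xi+|\xi|y}a_\pm(\xi)\,d\xi,\qquad|\partial^\gamma a_\pm|\le C_{T,\gamma}|\xi|^{6-|\gamma|},
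\end{equation*}
with $a_\pm$ compactly supported. By \eqref{kernel}, Lemma \ref{identities} (ii) applies. By Plancherel's identity, $\nabla_Xh$ is bounded in $L^2(\{y<L\})$ and $\sup_{|y|\le L}|h_t|$ is bounded in $L^2(\R^2)$, uniformly in $t$. Both $\nabla_Xh$ and $h_t$ decay rapidly in $t$ for $|X|\le C_0\jb{t}$, while $\mathcal E(t,C_0\jb{t})\to0$. Hence $\mathcal A_h(t)\to0$ as $t\to\pm\infty$.

The same is true for each exact solution $Q_j^+(\cdot-c_j^+t-a_j)$, $t\in\R$, whose stress we denote by $\T_j^0$. Setting $\mathbb D=\T-\sum_j\T_j^0$, we obtain from \eqref{harmonic}
\begin{equation}\label{zero}
\int_\R\int\nabla_X^2h:d\mathbb D\,dt=0.
\end{equation}
Note that $|\mathbb D|$ has bounded mass, and that $|\mathbb D|(\{|X|>r\})$ obeys the bound \eqref{exterior}.

\underline{\bf Times outside $[T,2T]$}. In the region $|X|\le C_0\jb{t}$, we use \eqref{h1} for $|t|\le T^{3/2}$ and \eqref{h2} for $|t|\geq T^{3/2}$. This gives $|\nabla_X^2h|\les T^{-4}\jb{t}^{-2}$. For the complementary region, \eqref{exterior} and $\delta<\frac16$ imply
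\begin{equation*}
\int_{C_0\jb{t}\le2r}|\mathbb D|\big(\{|X|>\max(r,C_0\jb{t})\}\big)\,dt\les r^{-\frac32-\delta}.
\end{equation*}
By \eqref{h1}, the times $t\notin[T,2T]$ therefore contribute to \eqref{zero} at most
\begin{equation}\label{outside}
CT^{-4}+C\sum_{r\text{ dyadic}}\min\{1,r/T^2\}^4\,r^{-\frac32-\delta}\les T^{-3-2\delta}.
\end{equation}

\underline{\bf Times in $[T,2T]$}. Let $A=\chi(X/(4C_0T))\mathcal R$. By \eqref{h3}, $|A|\les T^{1-n}$ and $|\nabla_XA|\les T^{-n}$. In the flattened variables, the bulk part of $\int A:d(\T-\sum\T_j)$ is
\begin{equation*}
\int_{\R^3_-}\Big(A(x,y+\eta):\tilde u\otimes\tilde u-\sum_jA(x,y+\eta_j):\tilde u_j\otimes\tilde u_j\Big)dX.
\end{equation*}
It is $O(T^{1-n}\vt)$, because $\|v\|\les\vt$, $\int|\eta-\eta_j||\tilde u_j|^2\les\vt$, and $\int|\tilde u_j||\tilde u_k|\les T^{-3}\log T$ for $j\neq k$. The surface part obeys the same bound, since $\mathcal C$ is a smooth function of $\nabla\eta$ which vanishes to second order at zero. By \eqref{centers}, replacing $\T_j$ by its translate $\T_j^0$ costs $O(T^{-n}T^{-1-\delta})$. Finally, \eqref{h3} and \eqref{exterior} give
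\begin{equation*}
\begin{aligned}
\int|\mathcal R-A|\,d|\mathbb D|&\les T^{-M}+\sum_{r\gtrsim T\text{ dyadic}}\min\Big\{\frac r{T^2},\Big(\frac r{T^2}\Big)^{n-1}\Big\}\big(r^{-3}+\vt^2\omega(t,r)^{\frac53}\big)\\
&\les T^{-n-2}+T^{-4-2\delta}.
\end{aligned}
\end{equation*}
Thus $\int\mathcal R:d\mathbb D=O(T^{-n-1-\delta})$. Combining this with \eqref{zero} and \eqref{outside}, we find
\begin{equation*}
T^{4-2n}\int q(t/T)\int\nabla_X^2H_\ell:d\mathbb D\,dt=O(T^{-n-\delta}).
\end{equation*}
The functions $\int\nabla_X^2H_\ell:d\T_j^0$ are affine in $t$, so they do not contribute. The proposition follows.
\end{proof}

\section{Inelasticity of the collisions}\label{collisions}

From now on $t$ is large and positive, and $N=N_+$. We identify $\R^2$ with $\mathbb C$. Juxtaposition is the complex product, and $z\cdot z'=\re(\bar zz')$. Define
\begin{equation}\label{potential}
W_{jk}(z)=\frac1{2\pi}(P_j\cdot\nabla)(P_k\cdot\nabla)\frac1{|z|}=\frac{3(P_j\cdot z)(P_k\cdot z)-|z|^2P_j\cdot P_k}{2\pi|z|^5},
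\end{equation}
and
\begin{equation*}
W=\sum_{j<k}W_{jk}(c_j-c_k),\qquad G_j=-\frac13\sum_{k\neq j}\nabla W_{jk}(c_j-c_k).
\end{equation*}
Since $W_{jk}=W_{kj}$ is even and homogeneous of degree $-3$,
\begin{equation}\label{euler}
\sum_jG_j=0,\qquad\sum_jc_j\cdot G_j=W.
\end{equation}

Fix $r_0>0$ with $5r_0<|c_j-c_k|$ for $j\neq k$, and set
\begin{equation*}
\chi_j(t,x)=\chi\Big(\frac{x-c_jt}{r_0t}\Big),\qquad p_j(t)=\int\chi_j\,\mm\,dx.
\end{equation*}
If a set $\mathcal O\subset\R^2$ is at distance $\gtrsim t$ from all the $x_j(t)$, then Lemma \ref{solitary} (i) and \eqref{pure} give
\begin{equation}\label{away}
\|\eta\|_{L^2(\mathcal O)}+\|\nabla\psi\|_{L^2(\mathcal O)}\les t^{-2}.
\end{equation}

\begin{lemma}\label{force}
As $t\to\infty$, $p_j(t)=P_j-G_jt^{-3}+o(t^{-3})$.
\end{lemma}

\begin{proof}
Clearly $p_j\to P_j$. Given $a\in\R^2$, apply \eqref{momentum} with $V=\chi_ja$ and $\beta=y\chi(y/t)$. Then $\bV(t,X)=\bV^0(X/t)$, where $\bV^0$ is a fixed compactly supported divergence-free field. It equals $a$ near $c_j$ and vanishes near the other $c_k$. By \eqref{away}, the first and last terms on the right of \eqref{momentum} are $O(t^{-5})$. So is the surface part of the middle term, since $\nabla\eta$ also satisfies \eqref{away}.

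Let $w_k=\frac1{2\pi}\nabla_X(P_k\cdot\nabla)|X-c_k|^{-1}$ and $w=\sum w_k$. By Lemma \ref{solitary} and \eqref{error}, $t^3\tilde u(t,t\,\cdot)\to w$ in $L^2$ on the part of $\R^3_-$ where $\nabla_X\bV^0\neq0$. Using the symmetry in $y$, we obtain
\begin{equation*}
t^4a\cdot\dot p_j\to\frac12\int_{\R^3}\nabla_X\bV^0:w\otimes w\,dX.
\end{equation*}
To compute this integral, convolve each $w_k$ with a radial mollifier of small support. By the mean value property, this does not change $w$ on the support of $\nabla_X\bV^0$. Since $w\cdot\nabla_Xw$ is a gradient, the limit equals $-\frac12\int(a\cdot w)\dv_Xw_j\,dX$. Here $\dv_Xw_j$ is the mollification of $-2P_j\cdot\nabla\delta_{c_j}$. The contribution of $a\cdot w_j$ vanishes by parity. The other terms give
\begin{equation*}
-\sum_{k\neq j}(P_j\cdot\nabla)(a\cdot w_k)(c_j)=3a\cdot G_j.
\end{equation*}
Thus $\dot p_j=3G_jt^{-4}+o(t^{-4})$, and we integrate from $+\infty$.
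\end{proof}

In the next two lemmas, $t\in[T,2T]$, $R=T^{5/4}$ and $\chi_R=\chi(x/R)$. All errors are uniform in $t$ as $T\to\infty$. We define
\begin{equation*}
I_0=\int\chi_R\,\bar\zeta\,\mm\,dx,\qquad I_1=\int\chi_R\,\zeta\,\mm\,dx,\qquad I_2=\int\chi_R\,\zeta^2\,\mm\,dx.
\end{equation*}

\begin{lemma}\label{moments}
With $E_g=\frac g2\int\eta^2dx$, one has
\begin{equation}\label{derivatives}
\dot I_0=S_0+2E_g+o(T^{-3}),\qquad\dot I_1=S_1+o(T^{-3}),\qquad\dot I_2=S_2+o(T^{-2}).
\end{equation}
Moreover, up to affine functions of $t$,
\begin{equation}\label{values}
\begin{gathered}
I_0=\sum_j\bar x_jp_j+o(T^{-2}),\qquad I_1=\sum_jx_jp_j+o(T^{-2}),\\
I_2=\sum_jx_j^2p_j+o(T^{-1}).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{momentum} with $\beta=y\chi(y/R)$ and with $V$ equal to $\chi_R$ times $x$, $x^\perp$, $\nabla H_1$ or $\nabla H_2$. The last two fields are treated by their real and imaginary parts. For $|X|\le R$, the field $\bV$ is $\nabla_XH_0$, a rotation, $\nabla_XH_1$ or $\nabla_XH_2$, respectively. The rotation does not contribute, because $\T$ is symmetric. The errors come from $|X|>R$. In the first three cases they are $O(\mathcal E(t,R))=O(T^{-15/4})$. In the last case they are bounded by a multiple of
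\begin{equation*}
\int_{|X|>R}|X|\,de\les R^{-2}+T^{-2-2\delta},
\end{equation*}
where we used \eqref{exterior}. This proves \eqref{derivatives}.

By \eqref{away}, replacing $\chi_R$ by $\sum\chi_j$ changes $I_0$ and $I_1$ by $O(RT^{-4})$, and $I_2$ by $O(R^2T^{-4})$. Let $\mm_j=\eta_j\nabla\psi_j$. By Lemma \ref{solitary} (i) and \eqref{pure},
\begin{equation*}
\int\chi_j|x-x_j|\,|\mm-\mm_j|\,dx\les\vt+T^{-3}\log T=o(T^{-2}).
\end{equation*}
Hence the same integral with the weight $|x-x_j|^2$ is $o(T^{-1})$. Since $|\mm_j|\les\jb{x-x_j}^{-6}$, the first and second moments of $\chi_j\mm$ about $x_j$ are constant up to $o(T^{-2})$ and $o(T^{-1})$, respectively. We expand $\bar\zeta$, $\zeta$ and $\zeta^2$ about $x_j$ and use \eqref{centers} to get \eqref{values}.
\end{proof}

The term $E_g$ in \eqref{derivatives} is eliminated by two more identities.

\begin{lemma}\label{virial}
There is a $C^1$ function $B$ on $[T,2T]$, constant up to $o(T^{-2})$, such that
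\begin{equation}\label{S0}
S_0=\frac d{dt}\big(2\re I_0+B\big)-\frac72\sum_j\dot x_j\cdot p_j+2E+o(T^{-3}).
\end{equation}
\end{lemma}

\begin{proof}
Write $E=K+E_g+E_\sigma$, where $K=K_h+K_v$ is the kinetic energy, split into its horizontal and vertical parts. Let $\widetilde E_\sigma=\sigma\int|\nabla\eta|^2|\bn|^{-1}dx$. By the definition of $\T$,
\begin{equation}\label{v1}
S_0=2K_h-4K_v+3\widetilde E_\sigma-2E_\sigma.
\end{equation}

First, consider $J=\int\chi_R\eta\psi\,dx$, and let $\chi^R=\chi(x/R)\chi(y/R)$. We have $\psi_t=-g\eta+\sigma\kappa-\frac12|u|^2+\phi_y\,u\cdot\bn$. The tensor $\Pi=u\otimes u-\frac12|u|^2\mathrm{Id}$ is divergence-free. Therefore
\begin{equation*}
\dot J=\int_{\Omega_t}\Big(u\cdot\nabla_X(\chi^R\phi)+\nabla_X(\chi^Ry\,\be):\Pi\Big)dX+\int\chi_R\,\eta(\sigma\kappa-g\eta)\,dx.
\end{equation*}
By H\"older's inequality and \eqref{error}, removing the cutoffs costs at most
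\begin{equation*}
C\mathcal E(t,R)+C\mathcal E(t,R)^{\frac12}\|\phi\|_{L^6(|X|>R)}\les T^{-\frac{15}4}.
\end{equation*}
Thus
\begin{equation}\label{v2}
\dot J=K_h+3K_v-2E_g-\widetilde E_\sigma+o(T^{-3}).
\end{equation}
Since $\eta_j$ has zero mass, for $k\neq j$ we have
\begin{equation*}
\int\eta_j\psi_k\,dx=\int\eta_j\big(\psi_k-\psi_k(x_j)\big)dx=O(T^{-3}\log T).
\end{equation*}
Using also $\psi_j\in L^2$, $\eta_j\in L^{4/3}$ and $\|\ve_\psi\|_{L^4}\les\vt$, we find $J=\sum\int\eta_j\psi_j+o(T^{-2})$.

Next, consider $J_1=\sum\int\chi_j\psi_j\eta\,dx$, which is also $\sum\int\eta_j\psi_j+o(T^{-2})$. Let
\begin{equation*}
\psi_*=\psi-\sum_j\chi_j\psi_j=\ve_\psi+\sum_j(1-\chi_j)\psi_j.
\end{equation*}
Then $\|\psi_*\|_{\dot H^{1/2}}\les T^{-3/2}$ and $\|\nabla\psi_*\|\les T^{-2}$. Differentiating $J_1$, and using \eqref{away}, \eqref{error} and \eqref{centers}, we obtain
\begin{equation*}
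\begin{aligned}
\sum_j\int\chi_j\psi_j\eta_t\,dx&=\dot J_1+\sum_j\dot x_j\cdot\int\eta\nabla(\chi_j\psi_j)\,dx+O(T^{-4}),\\
\int\psi_*\eta_t\,dx&=\sum_j\dot x_j\cdot\int\eta_j\nabla\psi_*\,dx+O(T^{-\frac72}).
\end{aligned}
\end{equation*}
The supports of the $\chi_j$ are disjoint, and $\|\chi_j\eta-\eta_j\|\les T^{-2}$. Hence
\begin{equation*}
p_j=\int\eta\nabla(\chi_j\psi_j)\,dx+\int\eta_j\nabla\psi_*\,dx+O(T^{-4}).
\end{equation*}
Since $2K=\int\psi\eta_t\,dx$, we conclude that
\begin{equation}\label{v3}
2K=\dot J_1+\sum_j\dot x_j\cdot p_j+o(T^{-3}).
\end{equation}

By \eqref{v1} and \eqref{v2}, $S_0+3\dot J=7K-4E_g-2E+o(T^{-3})$. Eliminating $E_g$ by \eqref{derivatives} gives
\begin{equation*}
S_0=2\re\dot I_0+3\dot J-7K+2E+o(T^{-3}).
\end{equation*}
Together with \eqref{v3}, this is \eqref{S0} with $B=3J-\frac72J_1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
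The system is invariant under $(\eta,\psi)(t)\mapsto(\eta,-\psi)(-t)$, so it suffices to treat the outgoing waves. By linear independence, we can choose a real $q\in C_0^\infty((1,2))$ with
\begin{equation*}
\int s^{-1}q(s)\,ds=1,\qquad\int s^iq(s)\,ds=0\quad(0\le i\le22).
\end{equation*}
Put $\Lambda[f]=\int q(t/T)f(t)\,dt$. This functional annihilates polynomials of degree at most $22$. It satisfies $\Lambda[t^{-1}]=1$, and $\Lambda[f]\to0$ if $f=o(T^{-1})$. Let $q^{(1)}$ and $q^{(2)}$ be the compactly supported primitives of $sq(s)$ and $q(s)$. Both satisfy the hypothesis of Proposition \ref{longwaves}, and
\begin{equation*}
\Lambda[tf]=-T^2\int q^{(1)}(t/T)\dot f\,dt,\qquad\Lambda[f]=-T\int q^{(2)}(t/T)\dot f\,dt.
\end{equation*}
Since $S_0+2E_g$ is real, \eqref{derivatives} and Proposition \ref{longwaves} give
\begin{equation}\label{lim1}
\Lambda[tI_1]\to0,\qquad\Lambda[I_2]\to0,\qquad\Lambda[t\im I_0]\to0.
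\end{equation}
By \eqref{centers}, \eqref{euler} and Lemma \ref{force},
\begin{equation*}
\sum_j\dot x_j\cdot p_j=\sum_jc_j\cdot P_j+\frac d{dt}\Big(\sum_j\xi_j\cdot P_j+\frac W{2t^2}\Big)+o(t^{-3}).
\end{equation*}
Set $\alpha_j=\alpha_j(T)=\Lambda[t\xi_j]\in\mathbb C$. We do not need to know that these numbers are bounded. Proposition \ref{longwaves} for $S_0$ and \eqref{S0} yield
\begin{equation}\label{lim2}
2\Lambda[t\re I_0]-\frac72\sum_j\alpha_j\cdot P_j-\frac74W\to0.
\end{equation}
On the other hand, by \eqref{values}, \eqref{centers} and Lemma \ref{force},
\begin{gather*}
\Lambda[tI_0]=\sum_j(\bar\alpha_jP_j-\bar c_jG_j)+o(1),\qquad\Lambda[tI_1]=\sum_j(\alpha_jP_j-c_jG_j)+o(1),\\
\Lambda[I_2]=\sum_j(2c_j\alpha_jP_j-c_j^2G_j)+o(1).
\end{gather*}
Substituting into \eqref{lim1} and \eqref{lim2}, we arrive at
\begin{gather}
\sum_j\alpha_jP_j\to\sum_jc_jG_j,\qquad2\sum_jc_j\alpha_jP_j\to\sum_jc_j^2G_j,\label{systemA}\\
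\sum_j\bar\alpha_jP_j\to-\frac52W+i\im\sum_j\bar c_jG_j.\label{systemB}
\end{gather}

\underline{\bf Proof of (ii)}. After a rotation, all $c_j$ are real, and so are all $P_j$ by Lemma \ref{solitary} (ii). The real part of the first relation in \eqref{systemA} gives $\sum\alpha_j\cdot P_j\to W$. The real part of \eqref{systemB} gives the limit $-\frac52W$ for the same quantity. Hence $W=0$. By \eqref{potential},
\begin{equation*}
W=\frac1\pi\sum_{j<k}\frac{P_j\cdot P_k}{|c_j-c_k|^3}.
\end{equation*}
If all velocities point in the same direction, every term is positive, so $N\le1$.

\underline{\bf Proof of (i)}. Suppose that $N=2$. After a rotation, $d=c_1-c_2$ is real and positive. Put $G=G_1=-G_2$ and $\theta_j=c_j/|c_j|=P_j/|P_j|$. The relations \eqref{systemA} form an invertible linear system for $\alpha_1P_1$ and $\alpha_2P_2$. Solving it, we find
\begin{equation*}
\alpha_jP_j\to\tfrac12dG,\qquad\text{and so}\qquad\bar\alpha_jP_j\to\tfrac12d\,\bar G\,\theta_j^2,\qquad j=1,2.
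\end{equation*}
Since $W=d\re G$ by \eqref{euler}, the relation \eqref{systemB} becomes
\begin{equation}\label{final}
\bar G(\theta_1^2+\theta_2^2)=-5\re G+2i\im G.
\end{equation}
The left side has modulus at most $2|G|$, so $\re G=0$. If $G\neq0$, then \eqref{final} gives $\theta_1^2=\theta_2^2=-1$. Both velocities are then purely imaginary, which contradicts $d>0$. Thus $G=0$, that is, $\nabla W_{12}(d)=0$.

Write $c_j=(b_j,b)$; the second components agree because $d$ is real. By Lemma \ref{solitary} (ii) and \eqref{potential}, the two components of $\nabla W_{12}(d)=0$ read
\begin{equation*}
2b_1b_2=b^2,\qquad b\,(b_1+b_2)=0.
\end{equation*}
If $b\neq0$, then $b^2=-2b_1^2$, which is impossible. If $b=0$, then one of the velocities vanishes, contrary to Lemma \ref{solitary} (ii). Therefore $N\neq2$.
\end{proof}

\section{Appendix}

Here we prove Lemma \ref{solitary}. The decay comes from a convolution inequality, in the manner of Bona and Li \cite{BL}.

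\begin{proof}[Proof of Lemma \ref{solitary}]
Let $\mathsf K(x)=\jb{x}^{-3}$, so that $\mathsf K\in L^1(\R^2)$ and $\mathsf K*\mathsf K\les\mathsf K$. Set
\begin{equation*}
\mu(x)=\|\eta\|_{C^2(B(x,1))},\qquad M=\mathsf K*\mu,\qquad L=2+\|\eta\|_{L^\infty}.
\end{equation*}
Since $Q\in\bigcap_sZ^s$, the functions $\mu$, $\phi$, $u$ are bounded and tend to zero at infinity, and $\mu\in L^2$. Also $\mu(x)\les M(x)\les\jb{x-x_0}^3M(x_0)$. We proceed in four steps.

\underline{\bf Step 1}. We bound the velocity in terms of $M$. For $y\le-L$, let
\begin{equation*}
\Gamma(X,X')=\frac1{4\pi}\Big(\frac1{|X-X'|}+\frac1{|(x,-y)-X'|}\Big).
\end{equation*}
It is harmonic in $X'$ for $|y'|<L$, and $\partial_{y'}\Gamma=0$ at $y'=0$. Therefore, on the surface, $\bn\cdot\nabla_{X'}\Gamma=-\dv_{x'}\int_0^\eta\nabla_{x'}\Gamma\,dy'$. Green's formula and $\bn\cdot u=-c\cdot\nabla\eta$ then give
\begin{equation}\label{green}
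\phi(X)=\int\big(c-\nabla\psi(x')\big)\cdot\int_0^{\eta(x')}\nabla_{x'}\Gamma(X,X')\,dy'\,dx'.
\end{equation}
The terms at infinity vanish by a cutoff argument, because $\phi\in L^6$ and $\eta\in L^2$. It follows that
\begin{equation}\label{ubound}
|u(X)|\les\int\jb{X-x'}^{-3}\mu(x')\,dx'
\end{equation}
for $y\le-L$.

Fix $x_0$, and consider $\varphi=\phi-\phi(x_0,-L)$ in the strip $-L<y<\eta$. Its Dirichlet data on the bottom and its Neumann data on the top are $O(\jb{x-x_0}^4M(x_0))$. For a small fixed $\lambda>0$, consider the harmonic function
\begin{equation*}
\sin\big(\lambda(y+2L)\big)\big(\cosh\lambda(x^1-x_0^1)+\cosh\lambda(x^2-x_0^2)\big).
\end{equation*}
Both this function and its outer normal derivative on the top are $\gtrsim e^{\lambda|x-x_0|/2}$. By the maximum principle, $|\varphi|\les M(x_0)$ for $|x-x_0|\le5$. Schauder estimates then bound the $C^{1/2}$ norm of $u$, near the surface and for $|x-x_0|\le4$, by $CM(x_0)$. With interior estimates, \eqref{ubound} follows in the whole fluid. Finally, Schauder estimates for the equation $\sigma\kappa=g\eta-c\cdot u+\frac12|u|^2$ give $\|\eta\|_{C^{2,1/2}(B(x_0,3))}\les M(x_0)$. Hence, for $\Lambda\geq1$,
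\begin{equation}\label{high}
\|(1-\chi(D/\Lambda))\eta\|_{C^2(B(x,1))}\les\Lambda^{-\frac12}M(x).
\end{equation}

\underline{\bf Step 2}. We treat the low frequencies. Apply \eqref{harmonic} to $Q(x-ct)$ and to smooth superpositions of $e^{-i\xi\cdot(x-ct)+|\xi|y}$ over compact sets of $\xi\neq0$. For these functions $\mathcal A_h$ is constant. With $\Xi=(-i\xi,|\xi|)$ and $\mathcal D(\xi)=g|\xi|+\sigma|\xi|^3-(c\cdot\xi)^2$, we obtain
\begin{equation*}
\widehat\eta(\xi)=\int e^{-ix\cdot\xi+|\xi|y}\,\frac{\Xi\otimes\Xi}{\mathcal D(\xi)}:d\T-|\xi|\int\!\!\int_0^\eta(\eta-y)e^{-ix\cdot\xi+|\xi|y}\,dy\,dx.
\end{equation*}
Since $|c|<c_*$, we have $\mathcal D(\xi)\gtrsim|\xi|$. Thus
\begin{equation}\label{mass}
\widehat\eta(\xi)=O(|\xi|)\qquad\text{as }\xi\to0.
\end{equation}
Moreover, \eqref{kernel} with $p=1$ and \eqref{ubound} give
\begin{equation}\label{low}
\|\chi(D/\Lambda)\eta\|_{C^2(B(x,1))}\le C_\Lambda\,\mathsf K*\Big(\mu^2+\int_{-\infty}^\eta|u|^2dy\Big)\le C_\Lambda'\,\mathsf K*(\gamma M),
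\end{equation}
where $\gamma=\mu+\int_{-\infty}^\eta|u|\,dy$. By \eqref{ubound} and $\mu\in L^2$, we have $|u|\les\jb{y}^{-2}$. So $\gamma$ is bounded and, by dominated convergence, tends to zero at infinity.

\underline{\bf Step 3}. We prove (i). For each $\theta'>0$ we have $\gamma M\le\theta'M+C_{\theta'}\mathsf K$. In \eqref{high} and \eqref{low}, choose first $\Lambda$ large and then $\theta'$ small. This gives, for every $\theta>0$,
\begin{equation*}
\mu\le\theta\,\mathsf K*\mu+C_\theta\,\mathsf K.
\end{equation*}
We take $\theta$ small and iterate, using that $\mu$ is bounded. The result is $\mu\les\mathsf K$. Now \eqref{ubound} yields $|u|\les\jb{X}^{-3}$, hence the bound on $\nabla\psi$. Integration in $y$ gives the bound on $\phi$.

\underline{\bf Step 4}. We prove (ii) and (iii). As $\eta\in L^1$, \eqref{mass} shows that $\int\eta=0$. Therefore $\int(c-\nabla\psi)\eta\,dx=-P$. Since $\nabla_{x'}\Gamma(X,0)=-\frac1{2\pi}\nabla|X|^{-1}$, statement (iii) follows by differentiating \eqref{green} and using dominated convergence.

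Next, apply \eqref{momentum} at $t=0$ with $V=\chi(x/R)x^\perp$ and $\beta=y\chi(y/R)$. As $R\to\infty$, the left side tends to $c^\perp\cdot P$ and the right side tends to zero. Finally,
\begin{equation*}
c\cdot P=-\int\psi\,c\cdot\nabla\eta\,dx=\int_\Omega|u|^2\,dX.
\end{equation*}
This is positive. Indeed, $u=0$ would give $\psi=0$ and $g\eta=\sigma\kappa$, and multiplying the latter by $\eta$ and integrating would give $\eta=0$. Thus $c\neq0$, and $P$ is a positive multiple of $c$.
\end{proof}

\end{document}
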